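\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Secant defectivity of toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the secant varieties of the toric variety of an arbitrary configuration $A$ of lattice points in $n$-space. We show that if $A$ is large in terms of $n$ and no hyperplane contains more than $|A|/(1000n)$ of its points, then every secant variety has the expected dimension. This fraction is optimal up to the constant. The proof rests on a structure theorem for defective varieties of any dimension, toric or not. We also use that theorem to show that defective lattice polytopes have bounded width, and to give a uniform non-defectivity bound for adjoint bundles.
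\end{abstract}

\maketitle

\section{Introduction}

A finite set $A\subset\ZZ^n$ which affinely spans $\RR^n$ defines a toric variety $X_A\subset\PP^{|A|-1}$, the closure of the image of $t\mapsto(t^a)_{a\in A}$. Its {\em $r$-th secant variety} $\sigma_r(X_A)$ is the closure of the union of the spans of $r$ points of $X_A$. Counting parameters gives
\[
\dim\sigma_r(X_A)\le\min\bigl(r(n+1),|A|\bigr)-1,
\]
and $X_A$ is {\em defective} if this inequality is strict for some $r$. Equivalently, general double points fail to impose the expected number of conditions on the polynomials supported on $A$. Defectivity is understood for Veronese varieties~\cite{AH95}, for many Segre--Veronese varieties~\cite{ABGO}, for secant lines of smooth toric varieties~\cite{CS}, and in dimension at most three~\cite{CC}.

Develin~\cite{Dev} proposed reading secant varieties off the point configuration. He described their tropical counterparts by regular subdivisions, found the expected dimension for configurations in general position, and showed by example that the dimension can drop when many points are collinear. Draisma~\cite{Dr} proved that the tropical dimension is a lower bound for the ordinary one. However, the configurations that occur in practice are very far from general position. The closest result we know that covers them is due to Laface, Massarenti and Rischter~\cite{LMR}: if $A$ is the set of lattice points of a polytope and has at most $m$ points on any hyperplane, then $\sigma_r(X_A)$ has the expected dimension for $r(n+1)\le|A|-m$. This omits the values of $r$ near $|A|/(n+1)$. Those values decide whether $X_A$ is defective, and they have so far been handled one family of varieties at a time.

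In this paper, we show that a defective toric variety must have a definite fraction of its configuration on one hyperplane. More precisely, if $|A|$ is large in terms of $n$ and $m\le|A|/(1000n)$, then {\em all} secant varieties of $X_A$ have the expected dimension. No convexity or other structure is required of $A$. The conclusion fails for $m$ about $2|A|/(n+1)$. Our results concern the ordinary secant varieties, and we do not determine the dimensions of the tropical ones.

Several ideas are borrowed. The stationarity argument of \AA dlandsvik~\cite{Ad}, in the form given by Blomenhofer and Casarotti~\cite{BC}, controls secant dimensions up to a bounded error. Abo, Brambilla, Galuppi and Oneto~\cite{ABGO} removed this error for Segre--Veronese varieties using the Horace method, which needs suitable divisors. We remove it instead by colliding triples of double points in two different ways and choosing between them with Rado's theorem. For earlier uses of collisions, see~\cite{GO}. We also use the greedy degenerations of~\cite{LMR}.

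In Section~\ref{main}, we state the main theorem together with a structure theorem for defective configurations, and set up the greedy degenerations. In Section~\ref{laplace}, we prove that any defective variety either lies in a cone of nearly critical size or satisfies a third-order Laplace equation after a small projection. In Section~\ref{cubic}, we work out what these equations mean for a point configuration. One exceptional case survives, that of points on a curve of low degree; in Section~\ref{onedim}, we settle it by real convexity and finish the proof. Section~\ref{examples} contains examples showing the limits of the results, and Section~\ref{apps} contains the applications to polytopes and adjoint bundles.

\section{Defective point configurations}\label{main}

In this section, we state our two results on toric varieties and prove two reduction lemmas. Throughout, we work over $\CC$, a {\em flat} is an affine subspace, and
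\[
c_n=70(n+1)^3 .
\]
A set is {\em nondegenerate} if it lies in no hyperplane.

\begin{thm}\label{thm-main}
For every $n\ge2$ there is a number $N_0(n)$ with the following property. If $A\subset\ZZ^n$ has at least $N_0(n)$ points and no hyperplane contains more than $|A|/(1000n)$ of them, then
\[
\dim\sigma_r(X_A)=\min\bigl(r(n+1),|A|\bigr)-1\qquad\text{for all }r\ge1 .
\]
\end{thm}

We will deduce this from the following statement, which has no size hypothesis.

\begin{thm}\label{thm-structure}
Let $n\ge2$, let $A\subset\ZZ^n$ affinely span $\RR^n$, and suppose that $X_A$ is defective. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] For some $k<n$, a $k$-dimensional flat contains more than $\frac{k+1}{n+1}(|A|-c_n)$ points of $A$.
\item[(b)] All but at most $c_n+3^n$ points of $A$ lie on the union of seven real hyperplanes and at most one real curve, which is irreducible, nondegenerate, and of degree less than $2n$.
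\end{enumerate}
\end{thm}

It is convenient to allow any finite set $A\subset\CC^n$. Let $L$ be the space of affine functions on $\CC^n$, and regard functions as vectors in $\CC^A$. Let $\rho_A(r)$ be the largest dimension of
\[
e^{v_1}L+\cdots+e^{v_r}L\subset\CC^A ,
\]
where the $v_i$ are linear forms. We call $A$ {\em non-defective} if $\rho_A(r)=\min(r(n+1),|A|)$ for all $r$. When $A\subset\ZZ^n$, the spaces $e^vL$ are the affine tangent spaces of $X_A$ along the torus, so Terracini's lemma gives $\dim\sigma_r(X_A)=\rho_A(r)-1$.

Suppose $A$ is nondegenerate, and let $\xi$ be a linear form whose real part is injective on $A$. Scan $A$ in increasing order of $\operatorname{Re}\xi$, keeping each point which is not in the affine span of the earlier ones. The $n+1$ points kept form a {\em greedy basis}. The next lemma is essentially the degeneration used in~\cite{LMR}.

\begin{lem}\label{greedy}
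If $B$ is a greedy basis of $A$, then $\rho_A(r)\ge n+1+\rho_{A\setminus B}(r-1)$. In particular, $A$ is non-defective if $A\setminus B$ is, and every configuration in general position is non-defective.
\end{lem}

\begin{proof}
Let $b_0,\ldots,b_n$ be the points of $B$ in order. Choose $f_i\in L$ with $f_i(b_i)=1$ and $f_i(b_j)=0$ for $j<i$. Then $f_i$ vanishes at every point of $A$ scanned before $b_i$, so as $s\to+\infty$ the vector $e^{s(\xi(b_i)-\xi)}f_i$ tends to the indicator vector of $b_i$. Thus $e^{-s\xi}L$ tends to $\CC^B$, and the inequality follows by semicontinuity. A configuration in general position can be reduced in this way to at most $n+1$ affinely independent points, and these are non-defective.
\end{proof}

By changing $\xi$ as we go, we can steer this process into a prescribed polyhedron.

\begin{lem}\label{steer}
Let $A\subset\RR^n$ have at most $m$ points on any hyperplane. Let $\Sigma$ be an intersection of $h$ open half-spaces, and suppose that $|A\cap\Sigma|>(hn+1)m$. Then there is a set $A_1\subset A\cap\Sigma$ with $|A_1|\ge|A\cap\Sigma|-hnm$ such that $A$ is non-defective if $A_1$ is.
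\end{lem}

\begin{proof}
We treat the half-spaces one at a time. Choose a real linear form $\xi$, injective on $A$, for which the points outside the current half-space come first. Remove greedy bases with respect to $\xi$ until none of these outside points is left.

While the remaining outside points are nondegenerate, the greedy basis consists entirely of outside points. Once they lie in a hyperplane, there are at most $m$ of them, and each further step removes at least one of them and at most $n$ other points. Each half-space therefore costs at most $nm$ points of $A\cap\Sigma$. More than $m$ points remain at all times, so the current set is always nondegenerate and the greedy bases exist. Now apply Lemma~\ref{greedy}.
\end{proof}

\section{Laplace equations}\label{laplace}

In this section, we prove a structure theorem for arbitrary defective varieties. Let $X$ be an irreducible variety of dimension $n\ge2$, and let $W\neq0$ be an $N$-dimensional space of rational functions on $X$. Fix commuting rational vector fields $\partial_1,\ldots,\partial_n$ which are independent at a general point. After shrinking $X$, we may assume that it is smooth, that $W$ consists of regular functions, and that the $\partial_i$ form a regular frame. Near each point, they are then the partial derivatives in some analytic coordinates.

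Let $T(p)\subset W^*$ be spanned by the functionals $f\mapsto f(p)$ and $f\mapsto\partial_if(p)$. We call $W$ {\em defective} if, for some $r$, the sum of $T(p_1),\ldots,T(p_r)$ at general points has dimension less than $\min(r(n+1),N)$. For a subspace $W'\ne0$ of $W$, the generic rank of $T(p)$ on $W'$ is $k+1$, where $k$ is the dimension of the image of the map to projective space given by $W'$.

Name the variables $x,y,z_3,\ldots,z_n$, and consider the set of $3n+4$ monomials
\[
\cP=\{x^iy^j: i+j\le3\}\ \cup\ \{z_k,\ xz_k,\ yz_k: 3\le k\le n\}.
\]
We identify a monomial with its exponent vector $\alpha$, and so with the operator $\partial^\alpha$.

\begin{thm}\label{thm-laplace}
If $W$ is defective, then it has a subspace $W'\neq0$ satisfying one of the following.
\begin{enumerate}
\item[(a)] The map given by $W'$ has image of dimension $k<n$, and $\dim W'>\frac{k+1}{n+1}(N-c_n)$.
\item[(b)] We have $\codim W'\le c_n$, and there are $g_\alpha\in\CC(X)$, not all zero, such that $\sum_{\alpha\in\cP}g_\alpha\partial^\alpha f=0$ for all $f\in W'$.
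\end{enumerate}
\end{thm}

Case (a) says that the image of $X$ lies in a cone over a variety of lower dimension. It is sharp up to the additive constant: for any such $W'$, the sum of $r$ spaces $T(p_i)$ has dimension at most
\begin{equation}\label{cone}
N-\dim W'+r(k+1),
\end{equation}
so $W$ is defective once $\dim W'>(k+1)\lceil N/(n+1)\rceil$.

The proof needs two lemmas. For the first, let $Z_1(p)$ and $Z_2(p)$ be subspaces of $W^*$, each spanned by the values at $p$ of a fixed list of operators $\partial^\alpha$. For $u=(u_1,u_2)\in\NN^2$, a {\em sum of type $u$} is a sum of $u_1$ spaces $Z_1(p)$ and $u_2$ spaces $Z_2(p)$, each at its own point. Let $\rho(u)$ be the dimension of a general sum of type $u$. Write $\zeta_i(W')$ for the generic rank of $Z_i(p)$ on $W'$, and put
\[
\mu(u)=\min_{W'\subset W}\bigl(\codim W'+u_1\zeta_1(W')+u_2\zeta_2(W')\bigr).
\]
Clearly $\rho(u)\le\mu(u)$. The following is a two-family version of the stationarity lemma of~\cite{Ad,BC}.

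\begin{lem}\label{stationary}
Let $\Lambda$ be an integer with $\Lambda\ge\zeta_1(W)+\zeta_2(W)$. For every $u$ there is $u'\ge u$ with $u_1'+u_2'\le u_1+u_2+\Lambda$ and $\rho(u')=\mu(u')$.
\end{lem}

\begin{proof}
Let $d_i(u)=\dim(D\cap Z_i(p))$, where $D$ is a general sum of type $u$ and $p$ is a further general point. These functions are nondecreasing in $u$, and $0\le d_1+d_2\le\Lambda$. As long as raising some coordinate of $u$ by one increases $d_1+d_2$, we do so. After at most $\Lambda$ steps we reach a type $u'$ where neither $d_1$ nor $d_2$ is changed by raising a coordinate by one.

Let $E$ be the intersection of all sums of type $u'$ which have dimension $\rho(u')$. We claim that $D\cap Z_i(p)\subset E$ for general $D$ of type $u'$ and general $p$. Let $D'$ be a second general sum of type $u'$, and pass from $D$ to $D'$ by exchanging one summand at a time. Two consecutive sums are contained in a general sum with one more summand. By the choice of $u'$, all three meet $Z_i(p)$ in spaces of the same dimension, and hence in the same space. So $D\cap Z_i(p)$ lies in a general $D'$, and by continuity in every $D'$ of dimension $\rho(u')$. This proves the claim.

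Now let $Z$ be a summand of a general $D$, and let $D^-$ be the sum of the others. Replacing $Z$ by a new general member of its family gives a sum $D'\supset D^-+E$, and the pair $(D',Z)$ is general. Hence $Z\cap(D^-+E)\subset E$. The summands of $D$ are therefore independent modulo $E$. Taking $W'=E^\perp$, we get $\rho(u')=\codim W'+u_1'\zeta_1(W')+u_2'\zeta_2(W')\ge\mu(u')$.
\end{proof}

The second lemma says that three double points can be traded for either of two sets of conditions, which differ in a single element.

\begin{lem}\label{collide}
Let $F$ be $\cP\setminus\{xy^2\}$ or $\cP\setminus\{x^2y\}$. For every $W'\subset W$ and $p\in X$, the rank on $W'$ of the functionals $f\mapsto\partial^\alpha f(p)$, $\alpha\in F$, is at most the rank on $W'$ of $T(p_1)+T(p_2)+T(p_3)$ at three general points.
\end{lem}

\begin{proof}
By symmetry we may take $F=\cP\setminus\{xy^2\}$. Use local coordinates centered at $p$. For functions $g$ of one variable, consider the span of the derivatives of order less than $i$ at $0$ and of order less than $j$ at $\varepsilon$. Divided differences give a basis of this span which tends, as $\varepsilon\to0$, to the derivatives of order less than $i+j$ at $0$.

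Let one double point approach a second, placed at $p$, along the $y$-axis. Apply the remark above to $f$ with $(i,j)=(2,2)$, and to $f_x$ and $f_{z_k}$ with $(i,j)=(1,1)$. The limiting functionals are those indexed by
\[
1,\ y,\ y^2,\ y^3,\ x,\ xy,\ z_k,\ yz_k .
\]
Now let the third double point approach along the $x$-axis. Apply the remark to $f$ with $(2,2)$, to $f_y$ with $(2,1)$, and to $f_{z_k}$ with $(1,1)$. This adds $x^2$, $x^3$, $x^2y$ and $xz_k$, which gives $F$. Rank cannot increase in either limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-laplace}]
Suppose that no subspace satisfies (a) or (b). A one-dimensional subspace shows that $N>c_n$. Put
\[
\ell=n+1,\qquad\Lambda=4\ell+1,\qquad s=\Lambda^2+\ell .
\]
Since $\ell\ge3$, we have
\begin{equation}\label{budget}
(s+\Lambda)(3\ell+1)=48\ell^3+55\ell^2+19\ell+2\le c_n .
\end{equation}
It is enough to obtain the expected dimension for $r=\lfloor N/\ell\rfloor$ and $r=\lceil N/\ell\rceil$. Write $r\ell=N+e$, so that $|e|<\ell$. We set aside $s$ triples of points, leaving $a=r-3s$ points. By~\eqref{budget},
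\[
(a-\Lambda)\ell\ge N-(3s+\Lambda+1)\ell\ge N-c_n>0 .
\]

Let $Z^+(p)$ be spanned by the $3\ell+1$ functionals indexed by $\cP$, and $Z^-(p)$ by the $3\ell-1$ functionals indexed by $\cP\setminus\{x^2y,xy^2\}$. Take $Z_1=T$ and $Z_2=Z^\pm$, and let $q=3\ell\pm1$ accordingly. We claim that
\begin{equation}\label{mu}
\mu(u)\ge\min(N,\ u_1\ell+u_2q)\qquad\text{whenever }u_1\ge a-\Lambda\text{ and }u_2\le s+\Lambda .
\end{equation}
We check this for each $W'$ in the definition of $\mu$. The subspace $W'=0$ contributes $N$. If $1\le\zeta_1(W')\le n$, the failure of (a) gives $\dim W'\le u_1\zeta_1(W')$, so $W'$ contributes at least $N$. Suppose that $\zeta_1(W')=\ell$. If $\codim W'>c_n$, then $\codim W'>u_2q$ by~\eqref{budget}. If $\codim W'\le c_n$, then $\zeta_2(W')=q$ by the failure of (b). In both cases $W'$ contributes at least $u_1\ell+u_2q$, which proves~\eqref{mu}.

First apply Lemma~\ref{stationary} with $Z^-$ and $u=(a,s)$. The resulting type $u'$ involves at most $N+e-s+\Lambda(3\ell-1)\le N$ functionals, and by~\eqref{mu} they are independent. Therefore a general sum
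\[
D=T(p_1')+\cdots+T(p_a')+Z^-(p_1)+\cdots+Z^-(p_s)
\]
has dimension $N+e-s$. Next apply the lemma with $Z^+$ and $u=(a-\Lambda,s-\Lambda)$. This type involves $N+e+s-\Lambda^2\ge N$ functionals, so $\rho(u')=N$, and $u'\le(a,s)$. Therefore
\[
D+Z^+(p_1)+\cdots+Z^+(p_s)=W^* .
\]

At each $p_i$ we have the pair of functionals indexed by $x^2y$ and $xy^2$. We have just shown that these $s$ pairs span $W^*/D$, which has dimension $s-e$. The $p_i$ are general and play symmetric roles, so the dimension $\varphi(j)$ spanned in $W^*/D$ by $j$ of the pairs depends only on $j$. By submodularity, the increments of $\varphi$ are nonincreasing nonnegative integers. Hence $\varphi(j)\ge\min(j,s-e)$.

Rado's theorem~\cite{Ox} says that a finite family of sets of vectors has an independent system of representatives if every $j$ of the sets span a space of dimension at least $j$. We apply it to the first $\min(s,s-e)$ pairs, and choose representatives of any other pairs arbitrarily. Together with $D$, the chosen functionals span a space of dimension at least
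\[
N+e-s+\min(s,s-e)=\min(r\ell,N).
\]
At each $p_i$ we now have one of the two sets of conditions in Lemma~\ref{collide}. Replace these sets, one at a time, by three spaces $T$ at general points. Applying that lemma to the subspace annihilated by all the other conditions shows that the total rank does not drop. We end with $a+3s=r$ spaces $T$ whose sum has the expected dimension, so $W$ is not defective.
\end{proof}

\section{Cubic relations}\label{cubic}

In this section, we prove Theorem~\ref{thm-structure}. For a toric variety, a Laplace equation is a polynomial relation on the point configuration. We call a set $Y\subset\CC^n$ {\em special} if, for every choice of linear coordinates $x,y,z_3,\ldots,z_n$, the monomials in $\cP$ are linearly dependent as functions on $Y$. We study special sets by cutting down to curves, and then to their hyperplane sections.

The differential argument in the first lemma is a version of the classical link between secant defect and the third fundamental form; compare~\cite{GH}.

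\begin{lem}\label{section}
Let $S\subset\CC^{n-1}$ be finite, and let $L$ be the $n$-dimensional space of affine functions on $\CC^{n-1}$. Suppose that for every linear form $\eta$, the subspace $L+\eta L+\CC\eta^3$ of $\CC^S$ has dimension less than $2n$. Then $S$ lies in the union of two hyperplanes and a point.
\end{lem}

\begin{proof}
Suppose not. Then $S$ is nondegenerate. A greedy basis lies in the union of a hyperplane and a point, so its complement in $S$ is nondegenerate as well. By Lemma~\ref{greedy}, $\rho_S(2)=2n$. We will show that $\rho_S(2)\le2n-1$.

Put $U(\eta)=L+\eta L\subset\CC^S$. This has dimension at most $2n-1$, and is unchanged if we add a constant to $\eta$. If $\eta=0$ is a hyperplane spanned by points of $S$, then $L$ has rank $n-1$ on those points. The space $\eta L$ vanishes there, and it has dimension $n$ because the other points of $S$ are nondegenerate. Hence $\dim U(\eta)=2n-1$ for this $\eta$, and so for general linear $\eta$.

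By hypothesis, for general $\eta$ we can then write, as functions on $S$,
\[
\eta^3=\eta\,\kappa(\eta)+\lambda(\eta),
\]
with $\kappa(\eta)$ a linear form and $\lambda(\eta)\in L$. These are unique and depend rationally on $\eta$. Differentiating in the direction of a linear form $\theta$ gives $(3\eta^2-\kappa(\eta))\theta\in U(\eta)$. Also $3\eta^2-\kappa(\eta)\in U(\eta)$, so
\begin{equation}\label{curvature}
\bigl(\eta^2-\tfrac13\kappa(\eta)\bigr)L\subset U(\eta).
\end{equation}

Solve the differential equations $v'=\eta$, $\eta'=-\frac13\kappa(\eta)$ in the space of linear forms, with $v(0)=0$ and $\eta(0)=\eta_0$ general. For $f\in L$ we have
\[
(e^vf)'=e^v\eta f,\qquad(e^v\eta f)'=e^v\bigl(\eta^2-\tfrac13\kappa(\eta)\bigr)f .
\]
By~\eqref{curvature}, both derivatives lie in $e^vU(\eta)$. The subspace $e^{v(t)}U(\eta(t))$ is therefore independent of $t$ for small $t$, and it contains both $L$ and $e^{v(t)}L$. Since $v(t)=t\eta_0+O(t^2)$, for fixed small $t\ne0$ the forms $v(t)$ fill an open set as $\eta_0$ varies. Thus $\dim(L+e^vL)\le2n-1$ for $v$ in an open set, and hence for all $v$. This gives $\rho_S(2)\le2n-1$, a contradiction.
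\end{proof}

Next we need a form of the trisecant lemma for reducible curves. We identify $p\in\CC^n$ with $\hat p=(1,p)\in\CC^{n+1}$, so that any finite set of points carries a matroid. Recall that a set is {\em connected} in a matroid if any two of its elements lie in a common circuit inside it. Every set is the disjoint union of its connected components, and their ranks add up to its rank~\cite{Ox}.

\begin{lem}\label{trisecant}
Let $C\subset\CC^n$ be a reduced curve and $H$ a general hyperplane. If $I\subset C\cap H$ is connected, of rank $k$, and $|I|\ge2$, then the irreducible components of $C$ which meet $I$ lie in a common $k$-dimensional flat.
\end{lem}

\begin{proof}
Regard $H$ as a linear form on $\CC^{n+1}$. As $H$ varies in a small neighborhood, the points $p_i$ of $I$ move holomorphically and their matroid is constant. Let $t_i\in\{0\}\times\CC^n$ be the tangent vector to $C$ at $p_i$ with $H(t_i)=1$. The derivative of $\hat p_i$ in the direction of a linear form $\phi$ is $-\phi(\hat p_i)t_i$. Let $\Pi$ be the span of the $\hat p_i$.

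Differentiating the relation $\sum\lambda_i\hat p_i=0$ of a circuit gives $\sum\lambda_i\phi(\hat p_i)t_i\in\Pi$. As $\phi$ varies, the coefficients $\lambda_i\phi(\hat p_i)$ run over all tuples with sum zero. So $t_i-t_j\in\Pi$ for any two points in a circuit, and hence for any two points of $I$. The space $\Pi'=\Pi+\CC t_i$ thus has dimension $k+1$ and does not depend on $i$.

All derivatives of all the $\hat p_j$ lie in $\Pi'$. If $\phi(\hat p_i)=0$, then $p_i$ does not move to first order in the direction $\phi$, so the derivative of $t_i$ is a multiple of $t_i$. Hence $\Pi'$ has zero derivative in that direction. Using two different points of $I$, we see that such directions span all directions. So $\Pi'$ is constant, and it contains the branches of $C$ through the points of $I$.
\end{proof}

\begin{prop}\label{special}
Let $C\subset\CC^n$ be a special reduced curve. Then its nondegenerate irreducible components have total degree less than $2n$, and its other components are covered by seven hyperplanes.
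\end{prop}

\begin{proof}
Let $H=\{x=c\}$ be a general hyperplane, and put $S=C\cap H$. Complete $x$ to linear coordinates in any way, and take a nonzero combination of the monomials in $\cP$ which vanishes on $C$. Divide it by the highest possible power of $x-c$, and then set $x=c$. The result is a nonzero combination of the $2n$ monomials $1,y,y^2,y^3,z_k,yz_k$ which vanishes on $S$. As $y$ is arbitrary, Lemma~\ref{section} applies to $S\subset H$. We obtain a partition
\[
S=S_1\sqcup S_2\sqcup S_3,\qquad\operatorname{rank}S_1,\ \operatorname{rank}S_2\le n-1,\qquad|S_3|\le1 .
\]

By Lemma~\ref{trisecant}, no circuit of rank less than $n$ contains a point of a nondegenerate component. Therefore each of $S_1$ and $S_2$ contains at most $n-1$ such points, and the nondegenerate components have total degree at most $2n-1$.

We now cover the degenerate components by subspaces of $\CC^{n+1}$. Split each $S_j$ into its connected components. One of rank $k$ with at least two points gives, by Lemma~\ref{trisecant}, a subspace of dimension $k+1\le\min(n,2k)$ containing every irreducible component of $C$ that meets it. If a degenerate component of $C$ is not yet covered, then each of its points in $S$ is by itself a connected component of some $S_j$. If it spans a flat of dimension $k$, it has degree at least $k$, so there are at least $k$ such points. We cover it by its own span, which again has dimension $k+1\le\min(n,2k)$.

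Each of our subspaces has dimension at most $n$, and the dimensions add up to at most $2\sum_j\operatorname{rank}S_j<4n$. Whenever two of them have dimensions adding up to at most $n$, replace them by their sum. When this stops, at most seven are left, since eight would have total dimension more than $4n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-structure}]
Let $W$ be spanned by the monomials $t^a$, $a\in A$, on the torus. Any linear coordinates $x_1,\ldots,x_n$ on $\CC^n$ give commuting invariant vector fields with $\partial_it^a=x_i(a)t^a$. Theorem~\ref{thm-laplace} supplies a subspace $W'$.

The subspaces of a given dimension on which a given list of operators $\partial^\alpha$ has rank at most a given number, at every point, form a closed torus-invariant subset of the Grassmannian. By Borel's fixed point theorem, we may therefore assume that $W'$ is spanned by the monomials of a subset $A'\subset A$. Case (a) of Theorem~\ref{thm-laplace} then gives case (a) here.

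Otherwise, for each choice of coordinates, the monomials in $\cP$ are dependent on some $A'$ with $|A\setminus A'|\le c_n$. There are finitely many subsets $A'$, dependence is a closed condition on the coordinates, and $\mathrm{GL}_n$ is irreducible. So a single $A'$ works for all coordinates, that is, $A'$ is special.

Let $Y\supset A'$ be the common zero set of all polynomials of degree at most three which vanish on $A'$. Then $Y$ is special and is defined over $\RR$. By B\'ezout's theorem, it has at most $3^n$ isolated points. Any finite subset of an irreducible variety of positive dimension lies on an irreducible curve in that variety. So in each positive-dimensional component of $Y$ we can choose an irreducible curve with the same affine span, and in a component of dimension at least two we choose two different such curves. Apply Proposition~\ref{special} to the union of these curves.

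The degenerate positive-dimensional components of $Y$ are covered by seven hyperplanes, and the real points of a complex hyperplane lie in a real one. A nondegenerate irreducible curve has degree at least $n$, so at most one was chosen. Hence $Y$ has at most one nondegenerate component, and this is a curve of degree less than $2n$. Being unique, it is real. This is case (b).
\end{proof}

\section{The one-dimensional case}\label{onedim}

In this section, we handle configurations which lie almost entirely on a curve of low degree, and then prove Theorem~\ref{thm-main}. Such configurations can be special, so Section~\ref{laplace} does not apply to them. The point is that on a curve of degree less than $2n$, two branches cannot follow each other closely for long. We can therefore isolate an arc and steer the greedy process into it.

\begin{prop}\label{curve}
For all $n\ge2$ and $j\ge0$ there is a number $N_1(n,j)$ with the following property. Let $A\subset\RR^n$ be a finite set of at least $N_1(n,j)$ points, all but at most $j$ of which lie on an irreducible nondegenerate real curve $C$ of degree less than $2n$. Then $A$ is non-defective.
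\end{prop}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $n$ and $j$. Every hyperplane contains at most $m=2n+j$ points of $A$.

Choose real linear coordinates $x_1,\ldots,x_n$ such that $x=x_1$ is a finite map on $C$. For $1\le k\le n$, the Wronskian of $1,x_1,\ldots,x_k$ with respect to $x$ is a rational function on $C$. It is nonzero because $C$ is nondegenerate, and it has bounded degree. Cut the real $x$-axis at the values taken by $x$ at the singular points of $C$, at the ramification points of $x$, at the zeros of these Wronskians, and at the points of $A\setminus C$. The number of cuts is bounded, and so is the number of points of $A$ lying over them.

Over each resulting open interval, the real points of $C$ form fewer than $2n$ disjoint analytic graphs. On each graph the Wronskians do not vanish, so a nonzero affine function has at most $n$ zeros there, counted with multiplicity~\cite[Chapter XI]{KS}. In particular, the points of one graph are in general position.

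Put $K=2n^2$, and let $M$ be a number to be chosen below. If $|A|$ is large enough, some graph $\gamma$ contains at least $KM$ points of $A$. Choose points $q_1,\ldots,q_{K-1}$ of $\gamma\setminus A$, in order, dividing $\gamma$ into open arcs $\gamma_1,\ldots,\gamma_K$ with at least $M$ points of $A$ in each. A hyperplane through $n$ of the $q_i$ crosses $\gamma$ at those points and meets it nowhere else. Consider the arrangement of all such hyperplanes, together with the hyperplanes $x=\text{const}$ through the $q_i$ and over the finite endpoints of the interval. Let $\Sigma_i$ be the open cell containing $\gamma_i$. It is an intersection of at most $h=\binom Kn+2$ open half-spaces.

We claim that another graph $\gamma'$ over the same interval meets at most $n$ of these cells. Suppose it meets $\Sigma_{i_0},\ldots,\Sigma_{i_n}$, where $i_0<\cdots<i_n$. The equation of the hyperplane through $q_{i_0},\ldots,q_{i_{n-1}}$ takes alternating signs on these cells, and $\gamma'$ visits them in order. So this hyperplane meets $\gamma'$ in at least $n$ points. It also meets $\gamma$ in $n$ points, contradicting $\deg C<2n$.

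There are at most $2n-2$ other graphs and $K>n(2n-2)$, so some cell $\Sigma_i$ meets none of them. Then $A\cap\Sigma_i$ lies on $\gamma$, is in general position, and has at least $M$ points. Taking $M>(hn+1)m$, we conclude by Lemmas~\ref{steer} and~\ref{greedy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Put $N=|A|$ and $m=N/(1000n)$, and suppose that $X_A$ is defective. For large $N$ we have $(N-c_n)/(n+1)>m$, so case (a) of Theorem~\ref{thm-structure} is impossible and case (b) holds.

The seven hyperplanes contain at most $7m$ points of $A$, and their complement has at most $128$ cells. Since $n\ge2$, some cell $\Sigma$ satisfies
\[
|A\cap\Sigma|\ge\frac{N-7m}{128}\ge0.0077N>(7n+1)m .
\]
Lemma~\ref{steer} gives a set $A_1\subset A\cap\Sigma$ with
\[
|A_1|\ge0.0077N-7nm=0.0007N,
\]
such that $A$ is non-defective if $A_1$ is. As $A_1$ avoids the seven hyperplanes, all but at most $j=c_n+3^n$ of its points lie on the curve. For large $N$ we have $|A_1|>j$, so that the curve is indeed present, and $|A_1|\ge N_1(n,j)$. By Proposition~\ref{curve}, $A_1$ is non-defective. Hence so is $A$, a contradiction.
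\end{proof}

\section{Examples}\label{examples}

In this section, we show that the fraction in Theorem~\ref{thm-main} has the right order, and that both cases of Theorem~\ref{thm-structure} are needed.

Our first example is a long line. Given a large $N$, put $r=\lceil N/(n+1)\rceil$. Take $2r+1$ collinear lattice points, and add general lattice points until there are $N$ in all. No hyperplane contains more than $2r+n$ of them. By~\eqref{cone},
\[
\rho_A(r)\le N-(2r+1)+2r<N,
\]
so $X_A$ is defective. Thus $1/(1000n)$ cannot be replaced by any number larger than $2/(n+1)$. With $n=2$ and $N=6$, this construction gives the configuration with five collinear points in~\cite[Section 4]{Dev}.

The second example is the classical strip $A=\{0,1,2\}\times\{0,\ldots,2d\}$. Through $2d+1$ general points there passes a curve supported on $\{0,1\}\times\{0,\ldots,d\}$. The square of its equation is supported on $A$ and is singular at these points, although $|A|=3(2d+1)$. So $X_A$ is defective. No line contains more than a third of $A$, so for large $d$ only case (b) of Theorem~\ref{thm-structure} holds.

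Finally, any set of points on a plane conic or cubic is special. If the curve is irreducible and the set is large, then Proposition~\ref{curve} shows that it is non-defective all the same. So a Laplace equation does not by itself force a defect.

This last example is the obstacle to extending Theorem~\ref{thm-main} beyond toric varieties, since our treatment of it uses the real structure. We do not know whether every defective $n$-fold in $\PP^{N-1}$ projects onto a variety of lower dimension which spans a space of dimension at least $\delta(n)N-1$, for some $\delta(n)>0$. We also do not know whether the hypothesis of Theorem~\ref{thm-main} forces the tropical secant varieties of~\cite{Dev} to have the expected dimension.

\section{Polytopes and adjoint bundles}\label{apps}

Theorem~\ref{thm-laplace} is easy to apply to a linear system which grows slowly under multiplication. Let $X$ and $W$ be as in Section~\ref{laplace}. Let $V$ be spanned by $1$ and algebraically independent rational functions $x_1,\ldots,x_n$ on $X$, and let $VW$ be the span of all products.

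\begin{thm}\label{growth}
If $4\dim W-3\dim VW>c_n$, then $W$ is not defective.
\end{thm}

\begin{proof}
Put $b=\dim VW-N$. We suppose that $W$ is defective and show that $N-c_n\le3b$. Take $\partial_i=\partial/\partial x_i$, and let $W'$ be given by Theorem~\ref{thm-laplace}.

Order $\NN^n$ by degree and then lexicographically. Expand functions at a general point $p$ in the coordinates $x_i-x_i(p)$, and let $B'\subset B$ be the sets of first exponents of the nonzero elements of $W'$ and $W$. Then $|B'|=\dim W'$ and $|B|=N$. The set $\partial B=\bigcup_i(B+e_i)\setminus B$ consists of further first exponents of $VW$, so $|\partial B|\le b$. If $W'$ satisfies a linear differential equation whose last term is $\partial^\alpha$, then differentiating the equation and evaluating at $p$ shows that $B'$ avoids $\alpha+\NN^n$.

Every line parallel to $e_i$ which meets $B$ contains a point of $\partial B$. So at most $b$ points of $B$ have a given $i$-th coordinate. In case (b), every $\beta\in B'$ has $\beta_i<\alpha_i$ for some $i$, and $|\alpha|\le3$. Hence $N-c_n\le|B'|\le3b$.

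In case (a), $W'$ satisfies $n-k$ first-order equations with distinct last terms $\partial_i$, so these $n-k$ coordinates vanish on $B'$. Walking from each point of $B'$ in each of these directions until we first leave $B$, we reach $(n-k)|B'|$ distinct points of $\partial B$. Therefore
\[
N-c_n<\frac{(n+1)\,b}{(k+1)(n-k)}\le3b . \qedhere
\]
\end{proof}

The ratio $4/3$ cannot be increased. For the strip in Section~\ref{examples}, with $x_1,x_2$ the torus coordinates, we have $4\dim W-3\dim VW=-9$ for every $d$.

The {\em lattice width} of a polytope $P$ is the least length of its image under a nonzero integral linear form.

\begin{cor}
There is an absolute constant $C$ such that if $P\subset\RR^n$, $n\ge2$, is a polytope of lattice width at least $Cn^2\log^3(2n)$, then $X_{P\cap\ZZ^n}$ is not defective.
\end{cor}

\begin{proof}
Let $\tau$ be the least number with $\tau P+\ZZ^n=\RR^n$. The flatness theorem of Reis and Rothvoss~\cite{RR} bounds the product of $\tau$ and the lattice width by a constant times $n\log^3(2n)$. So we may assume that $\tau\le1/(40n)$.

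Choose a measurable fundamental domain $D\subset\tau P$ for $\ZZ^n$. For $t\ge1$, the set $(tP\cap\ZZ^n)+D$ lies in $(t+\tau)P$, and $(tP\cap\ZZ^n)-D$ contains $(t-\tau)P$. Hence
\[
(t-\tau)^n\vol P\le|tP\cap\ZZ^n|\le(t+\tau)^n\vol P,\qquad\vol P\ge\tau^{-n}.
\]
For any hyperplane, $3\tau P$ contains a translate of $\tau P$ which misses it, and every such translate contains a lattice point. So $3\tau P$ contains $n+1$ affinely independent lattice points. Let $V$ be spanned by their monomials, divided by one of them, and let $W$ be spanned by the monomials of $P$. Then
\[
\frac{\dim VW}{\dim W}\le\Bigl(\frac{1+4\tau}{1-\tau}\Bigr)^n\le e^{5/39}<\frac{39}{34},\qquad\dim W\ge(39n)^n .
\]
Thus $4\dim W-3\dim VW>\frac12(39n)^n>c_n$, and Theorem~\ref{growth} applies.
\end{proof}

Alexander and Hirschowitz~\cite{AH00} proved that high powers of an ample line bundle are non-defective, with a threshold that depends on the variety. For adjoint bundles we get a threshold which depends only on the dimension.

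\begin{cor}
Let $X$ be a smooth projective variety of dimension $n\ge2$. Let $M$ be a big and globally generated line bundle, and let $Q$ be a nef line bundle. Then $H^0(X,K_X+dM+Q)$ is not defective for $d\ge4n+60$.
\end{cor}

\begin{proof}
By the Kawamata--Viehweg vanishing theorem~\cite{Laz}, $h(d)=h^0(K_X+dM+Q)$ equals the Euler characteristic for $d\ge1$. Let $X_j$ be the intersection of $j$ general members of $|M|$. It is smooth, and $M$ is big and nef on each of its components. By adjunction and vanishing, the $j$-th forward difference of $h$ at $1$ is $h_j=h^0(X_j,K_{X_j}+M+Q)\ge0$, and $h_n=M^n\ge1$. Therefore $h(d)=\sum_{j=0}^nh_j\binom{d-1}j$. For $d>n$, this gives
\[
h(d)\ge\binom{d-1}n,\qquad h(d+1)\le\frac d{d-n}\,h(d).
\]
Trivialize the bundles at the generic point, and let $V$ come from $n+1$ general sections of $M$. For $d\ge4n+60$ we obtain
\[
4\dim W-3\dim VW\ge\frac{d-4n}{d-n}\binom{d-1}n\ge\frac{60}n\binom{4n+59}{n-1}.
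\]
For $n=2,3,4$, the right side is $2010$, $49700$ and $1012875$, each larger than $c_n$. For $n\ge5$ it is at least $\frac{60}n\binom{4n+59}4\ge600(n+14)^3>c_n$. Theorem~\ref{growth} finishes the proof.
\end{proof}

The threshold must grow at least linearly in $n$, since on $\PP^n$ the choice $M=\mathcal O(1)$, $Q=0$, $d=n+3$ gives the defective system of quadrics.

\end{document}
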